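# The growth rate of degree bounds for ideal membership over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aschenbrenner proved that ideal membership in $\mathbb Z[X_1,\dots,X_N]$, for polynomials of degree at most $d$ and height at most $h$, has certificates of degree $(2d)^{2^{O(N\log(N+1))}}(h+1)$. We lower the exponent of $2d$ to $2^{N+1}$, and asymptotically to $(1+o(1))2^{N-1}$. We prove that it cannot be lowered below $2^{N-2}$. For syzygies over $\mathbb Z$ the optimal exponent is exactly $2^{N-1}$. Over a field it is at most the $N$th Fibonacci number.

## 1. Introduction

Let $X=(X_1,\dots,X_N)$ with $N\ge1$, and let $d\ge2$. The degree of a vector or matrix is the largest total degree of an entry. A *syzygy* of a matrix is an element of its kernel. The height of a nonzero integer polynomial is the logarithm of the largest absolute value of a coefficient.

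Let $\gamma(N,d,h)$ be the least $D$ with the following property. Whenever $f_0,\dots,f_n\in\mathbb Z[X]$ have degree $\le d$ and height $\le h$, and $f_0\in(f_1,\dots,f_n)$, we can write $f_0=\sum g_jf_j$ with $g_j\in\mathbb Z[X]$ of degree $\le D$.

For a ring $R$, let $S_R(N,d)$ be the least $D$ such that the syzygies of every row $(f_1,\dots,f_n)$ of degree $\le d$ over $R[X]$ are generated in degree $\le D$.

### Previous results

Aschenbrenner [1] proved
$$\gamma(N,d,h)\le(2d)^{2^{O(N\log(N+1))}}(h+1),\qquad S_{\mathbb Z}(N,d)\le(2d)^{2^{O(N\log(N+1))}}.$$
(The 2003 preprint states the exponent as $2^{O(N^2)}$.) These are the best bounds we know of. He also treated rings of integers of number fields, with a constant depending on the field. Noubissie [11] recently gave explicit bounds for rings of $S$-integers, with an exponent of the same shape. For Prüfer domains, Aschenbrenner [2] proved nonconstructively that a uniform bound for syzygies exists.

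Over a field, the method of Hermann [5] and Seidenberg [13] gives $(2d)^{2^N}$. For syzygies, Lazard [7, 8] lowered the growth rate of the exponent to about $3^{N/2}$. Mayr and Meyer [10] showed that doubly exponential growth is unavoidable. Yap's refinement [14] gives lower bounds with exponent $2^{(1/2-o(1))N}$.

### New results

Let $F_1=F_2=1$, $F_3=2,\dots$ be the Fibonacci numbers, so that $F_N=O(1.62^N)$. Put
$$\kappa(N)=\min\{2^{N+1},\ 2^{N-1}+10N^2F_N\}=(1+o(1))\,2^{N-1}.$$

**Theorem 1 (ideal membership).**

(a) For all $h\ge0$,
$$\gamma(N,d,h)\le(2d)^{\kappa(N)}(h+1).$$

(b) If $N\ge3$, $d\ge2^{N+2}$ and $h\ge d^{2^{N-2}}$, then
$$\gamma(N,d,h)\ge\bigl(d^2/2^{N+1}\bigr)^{2^{N-3}}h.$$

So the optimal exponent in a bound of the form $C(N)\,d^{\kappa}(h+1)$ has order exactly $2^N$. A factor $2+o(1)$ in this exponent remains undetermined. Part (a) is a special case of the next theorem.

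Let $K$ be a number field with ring of integers $\mathcal O$, and let $Ay=b$ be a linear system over $\mathcal O[X]$. For an embedding $\sigma:K\to\mathbb C$, let $H_\sigma$ be the maximum of $1$ and the numbers $|\sigma c|$, where $c$ runs over the coefficients of $(A,b)$. The height of the system is $h=[K:\mathbb Q]^{-1}\sum_\sigma\log H_\sigma$.

**Theorem 2 (systems).** If a system $Ay=b$ of $m$ equations of degree $\le d$ and height $h$ is solvable over $\mathcal O[X]$, then it has a solution of degree at most
$$[K:\mathbb Q]\,((m+1)d)^{\kappa(N)}(h+1).$$

**Theorem 3 (syzygies).**

(a) Let $R$ be a Prüfer domain. The syzygies of a matrix over $R[X]$ with $m$ rows and degree $\le d$ are generated in degree $\le((m+1)d)^{2^{N-1}}$.

(b) If $N\ge2$ and $d\ge2^{N+2}$, then $S_{\mathbb Z}(N,d)\ge(d^2/2^{N+1})^{2^{N-2}}$.

In particular, $S_{\mathbb Z}(N,d)=\Theta(d^{2^{N-1}})$ for each fixed $N\ge2$.

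**Theorem 4 (fields).** Let $k$ be a field. The syzygies of a matrix over $k[X]$ with $m$ rows and degree $\le d$ are generated in degree $\le(6md)^{F_N}$.

Thus Hermann's rate of one squaring per variable is the true rate over $\mathbb Z$, although it is not the true rate over any field. Theorem 4 also supplies the second term in $\kappa(N)$.

The upper bounds build on Hermann's elimination, Aschenbrenner's localization and choice of a minor of least valuation, and Lazard's elimination of two variables at a time. The lower bounds use repeated squaring as in [9, 10]. They need only one variable per squaring, because the exponent of the prime $2$ can perform all the zero tests.

## 2. Two standard tools

**Cramer syzygies.** Let $A$ be a matrix of rank $r$ over a domain, and fix $r$ independent rows. For a set $P$ of $r$ columns, let $\Delta_P$ be the corresponding minor. (The empty minor is $1$.) Given a common divisor $g$ of the $\Delta_P$, put $\delta_P=\Delta_P/g$.

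For $j\notin P$, Cramer's rule gives a syzygy $v_{P,j}$ of $A$. Its $j$th entry is $\delta_P$, its $i$th entry is $\pm\delta_{(P\setminus\{i\})\cup\{j\}}$ for $i\in P$, and its other entries are zero. If $\Delta_P\ne0$, then every syzygy $y$ satisfies
$$\delta_P\,y=\sum_{j\notin P}y_jv_{P,j},\tag{1}$$
because the difference is a syzygy supported on $P$. The same identity holds for the syzygies of any specialization of $A$ to a domain in which $\Delta_P$ stays nonzero.

**Base change.** The syzygies of degree $\le D$ of a matrix over $R[X]$ form the kernel of a map of finite free $R$-modules. So the syzygy module, and its submodule generated in degree $\le D$, both commute with flat extension of $R$. Similarly, solvability of $Ay=b$ in degree $\le D$ can be checked locally on $R$ and after faithfully flat extension.

If $R$ is a valuation domain with maximal ideal $\mathfrak p$, put $R(T)=R[T]_{\mathfrak pR[T]}$. This is a valuation domain, faithfully flat over $R$, with maximal ideal $\mathfrak pR(T)$ and infinite residue field.

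## 3. Elimination over a valuation domain

Let $V$ be a valuation domain, possibly a field. A bar denotes reduction modulo its maximal ideal. Let $A$ be an $m\times n$ matrix of degree $\le d$ over $V[X]$, and let $J\subseteq\{1,\dots,n\}$. Call a vector $y$ *$J$-constant* if $\bar y_j$ is a constant polynomial for every $j\in J$.

**Lemma 5.** Let $C\subseteq V$ consist of $md+1$ elements with distinct residues. After a suitable substitution $X_i\mapsto X_i+c_iX_N$ $(i<N)$ with $c_i\in C$, the following holds. For every syzygy $y$ there are a syzygy $y'$ and $u\in V[X]$ with $\bar u=1$ such that:

1. $\deg_{X_N}y'\le md$;
2. $uy-y'$ is a $V[X]$-combination of syzygies of degree $\le md$;
3. if $y$ is $J$-constant, then $\bar y'_j=\bar y_j$ for $j\in J$.

*Proof.* In Section 2, take for $g\in V$ a generator of the ideal generated by all coefficients of all the $\Delta_P$. Then some $\bar\delta_P$ is nonzero. Among such sets $P$, choose one with $|P\cap J|$ minimal. Write $\delta=\delta_P$ and $v_j=v_{P,j}$. These have degree $\le md$. By minimality,
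$$\overline{(v_j)_i}=0\qquad(i\in J,\ j\notin P\cup J).\tag{2}$$

Let $s=\deg\bar\delta\le md$. Choose the $c_i\in C$ so that the top-degree form of $\bar\delta$ does not vanish at $(\bar c_1,\dots,\bar c_{N-1},1)$. After the substitution, and after scaling $g$ by a unit, $\bar\delta$ is monic of degree $s$ in $X_N$. Write
$$\delta=X_N^s\,\omega+\rho,\qquad \deg_{X_N}\rho<s.$$
Then $\bar\omega=1$. Put $t=\deg_{X_N}\delta=s+\deg_{X_N}\omega$.

Given a syzygy $y$ and $j\notin P$, write $y_j=y_j^-+X_N^sq_j$, where $y_j^-$ collects the terms of $X_N$-degree $\le s$. Define the syzygy
$$y^*=\omega y-\sum_{j\notin P}q_jv_j.$$
For $j\notin P$ we have $y_j^*=\omega y_j^--\rho q_j$, so
$$\deg_{X_N}y^*_j\le\max\{t,\ \deg_{X_N}y_j-1\}.$$
If $y$ is $J$-constant, then $\bar q_j=0$ for $j\in J\setminus P$. Together with (2), this gives $\bar y^*_i=\bar y_i$ for all $i\in J$.

Iterate $y\mapsto y^*$ until we reach $y'$ with $\deg_{X_N}y'_j\le t$ for all $j\notin P$. Properties 2 and 3 hold with $u$ a power of $\omega$. Identity (1) gives $t+\deg_{X_N}y'\le t+md$, which is property 1. ∎

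Write the unknowns as $y_j=\sum_{l=0}^{md}y_{jl}X_N^l$ and compare powers of $X_N$ in $Ay=0$. This identifies the syzygies of $X_N$-degree $\le md$ with the syzygies of a matrix $A'$ over $V[X_1,\dots,X_{N-1}]$. The matrix $A'$ has degree $\le d$ and $m(md+d+1)$ rows. Its column $(j,l)$ has the same multiset of nonzero coefficients as column $j$ of the substituted matrix $A$. A $J$-constant vector corresponds to a $J'$-constant vector, where $J'=J\times\{0,\dots,md\}$.

Repeating this step gives the row counts $m_0=m$ and $m_{i+1}=m_i(m_id+d+1)$. Put
$$a_i=(m_i+1)d,\qquad a=a_0=(m+1)d,\qquad\beta=a^{2^{N-1}}.$$
Then $a_{i+1}=a_i^2-(d-1)a_i\le a_i^2-a_i$. Hence $a_0+\dots+a_{i+1}\le(a_0+\dots+a_i)^2$, and so
$$a_0+\dots+a_i\le a^{2^i}.\tag{3}$$

**Proposition 6.** Suppose $V$ has infinite residue field, and let $y$ be a syzygy of $A$.

(a) For some $u\in V[X]$ with $\bar u=1$, the vector $uy$ is a combination of syzygies of degree $\le\beta$.

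(b) If $y$ is $J$-constant, there is a syzygy $z$ of degree $\le\beta$ with $\bar z_j=\bar y_j$ for all $j\in J$.

*Proof.* By (3), it suffices to prove both statements with $d(m_0+\dots+m_{N-1})$ in place of $\beta$. With no variables they are trivial. Otherwise apply Lemma 5, and then apply the induction hypothesis to $A'$, $J'$ and the coefficient vector of $y'$. Passing from a syzygy of $A'$ back to a syzygy of $A$ increases the degree by at most $md$. Undoing the substitution preserves degrees and constants. ∎

**Proof of Theorem 3(a).** Let $Z'$ be the module generated by the syzygies of degree $\le\beta$. Suppose some syzygy $y$ is not in $Z'$. Choose a prime $\mathfrak P$ of $R[X]$ containing $(Z':y)$, and put $\mathfrak p=\mathfrak P\cap R$ and $V=R_{\mathfrak p}(T)$.

By faithful flatness over $R_{\mathfrak p}[X]$, some prime of $V[X]$ lies over $\mathfrak P$. It contains $\mathfrak pV[X]$ and $(Z':y)V[X]=(Z'V[X]:y)$. By Proposition 6(a), these two ideals generate the unit ideal, a contradiction. ∎

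## 4. The Fibonacci bound over a field

We prove Theorem 4. The idea is to make two-variable elimination steps overlap, so that the degree in each variable is bounded by the size of the system two steps earlier.

We may assume that $k$ is algebraically closed and $A\ne0$. Homogenize every entry of $A$ to degree $d$ with a new variable $X_{N+1}$. It suffices to treat the graded syzygy module $Z$ of this matrix, and we may change all $N+1$ variables linearly.

Let $Z(D)$ be the submodule of $Z$ generated in degree $\le D$. Let $f|_c$ be the result of setting $X_{c+1}=\dots=X_{N+1}=0$ in $f$. Let $\deg_c$ denote the degree in $X_1,\dots,X_c$. Define
$$s_0=m,\qquad D_0=0,\qquad D_1=md,$$
$$s_c=s_{c-1}(D_c+d+1),\qquad D_{c+2}=D_c+3s_cd.$$
Both sequences are increasing. We will choose coordinates so that the following holds for $1\le c\le N$.

> $(\mathrm L_c)$ Every homogeneous syzygy of $A|_c$ over $k[X_1,\dots,X_c]$ of degree $>D_c$ has the form $\tilde z|_c$ with $\tilde z\in Z(D_c)$.

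By taking a homogeneous component, we can choose $\tilde z$ homogeneous of the same degree. Call a vector $z$ *$c$-thin* if $\deg_iz\le D_i$ for $1\le i\le c$.

**Step 1: thinning.** *Assume $(\mathrm L_1),\dots,(\mathrm L_c)$, and let $c<c'\le N+1$. Every homogeneous syzygy $z$ of $A|_{c'}$ is congruent modulo $Z(D_c)|_{c'}$ to a $c$-thin homogeneous syzygy of the same degree.*

Treat $i=c,c-1,\dots,1$ in turn. Suppose $e=\deg_iz>D_i$. Write the part of $z$ with $\deg_i=e$ as $\sum_\nu X^\nu z_\nu$. Here the $X^\nu$ are distinct monomials in $X_{i+1},\dots,X_{c'}$, and the $z_\nu$ are nonzero and homogeneous of degree $e$ in $X_1,\dots,X_i$.

The part of $A|_{c'}z=0$ with $\deg_i=e+d$ gives $A|_iz_\nu=0$. Lift each $z_\nu$ by $(\mathrm L_i)$, and subtract $\sum X^\nu\tilde z_\nu|_{c'}$ from $z$. This lowers $\deg_iz$. It does not raise $\deg_jz$ for $j>i$, since $\deg_j\tilde z_\nu\le e=\deg_jz_\nu$. Repeating this proves the claim.

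**Step 2: coordinates.** The $c$-thin vectors form a graded free module over $k[X_{c+1},\dots,X_{N+1}]$, with a monomial basis of degree $\le D_c$. On this module $A$ acts by a graded matrix $A_c$ with $s_c$ rows and degree $\le d$.

Apply Section 2 to $A_c$, with $g$ the greatest common divisor of the $\Delta_P$. The $\delta_P$ are forms of degree $\le s_cd$. Their common zero set $\Sigma_c\subseteq\mathbb P^{N-c}$ is empty or has codimension at least $2$. The Cramer syzygies are homogeneous elements of $Z$ of degree $\le D_c+s_cd$.

Let $o_c=(1:0:\dots:0)\in\mathbb P^{N-c}$. Let $\Lambda_c\subseteq\mathbb P^{N-c}$ be the line on which all coordinates except $X_{c+1},X_{c+2}$ vanish. For $c=0,\dots,N-1$ in turn, change the variables $X_{c+1},\dots,X_{N+1}$ linearly so that:

* some minor $\Delta_P$ of $A_c$ is nonzero at $o_c$;
* if $c\ge1$, then $\Lambda_{c-1}\cap\Sigma_{c-1}=\varnothing$.

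The first condition holds for a general choice of the point $o_c$. So does the second. Indeed $o_{c-1}\notin\Sigma_{c-1}$, and projection from $o_{c-1}$ maps $\Sigma_{c-1}$ onto a closed subset of $\mathbb P^{N-c}$ of dimension less than $N-c$. It suffices to choose $o_c$ outside this subset.

The change at stage $c$ acts on $A_0,\dots,A_c$ by substitution in their entries. It fixes $o_i$ for $i\le c-1$ and $\Lambda_i$ for $i\le c-2$. So it preserves the earlier conditions.

**Step 3: lifting.** For $(\mathrm L_1)$, choose a minor $\Delta_P$ of $A_0=A$ that is nonzero at $o_0$. Then $\delta_P|_1$ is a nonzero scalar times $X_1^e$ with $e\le md$. A homogeneous syzygy of $A|_1$ of degree $>md$ is $\delta_P|_1$ times another syzygy. By (1), it is a combination of the $v_{P,j}|_1$.

Now let $0\le c\le N-2$ and assume $(\mathrm L_1),\dots,(\mathrm L_c)$. We prove $(\mathrm L_{c+2})$. Write $x=X_{c+1}$, $x'=X_{c+2}$ and $t=s_cd$, and let a hat denote restriction by $|_{c+2}$.

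Let $z$ be a homogeneous syzygy of $\hat A$ of degree $>D_c+3t$. By Step 1 we may assume that $z$ is $c$-thin, and so regard it as a syzygy of $\hat A_c$ over $k[x,x']$. Let $M$ be the $k[x,x']$-span of the restricted Cramer syzygies of $A_c$. It suffices to prove $z\in M$.

Since $g(o_c)\ne0$, we have $\hat\Delta_P\ne0$ whenever $\hat\delta_P\ne0$. Thus (1) shows that the ideal $\mathfrak a$ generated by all the $\hat\delta_P$ satisfies $\mathfrak a\ker\hat A_c\subseteq M$. The forms $\hat\delta_P$ have degree $\le t$ and no common zero on $\Lambda_c$. So $\mathfrak a$ contains two coprime binary forms of degree $t$, and hence all forms of degree $\ge2t-1$. In particular,
$$(x')^{2t}\ker\hat A_c\subseteq M.\tag{4}$$

Choose $P$ with $\delta_P(o_c)\ne0$. Then $\hat\delta_P$ is monic in $x$ up to a scalar. Subtracting homogeneous multiples of the $\hat v_{P,j}$, we may assume $\deg_xz_j<\deg\hat\delta_P$ for $j\notin P$. By (1), every entry of $z$ then has $x$-degree $\le t$. Each nonzero entry is a form of degree $>3t$, so $z$ is divisible by $(x')^{2t}$. The quotient is again a syzygy, and (4) gives $z\in M$.

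**Step 4: conclusion.** By Step 1, a homogeneous $z\in Z$ of degree $>D_N$ is congruent modulo $Z(D_N)$ to an $N$-thin syzygy of the same degree. The latter is divisible by $X_{N+1}$. Induction on the degree gives $Z=Z(D_N)$.

Put $b_c=6s_cd$. Since $D_c\le s_c$, we have $D_{c+2}+d+1\le b_c$, and therefore $b_{c+2}\le b_{c+1}b_c$. Also $b_1\le b_0^2$. Hence $b_c\le(6md)^{F_{c+2}}$. For $N\ge2$ we obtain $D_N\le b_{N-2}\le(6md)^{F_N}$. For $N=1$ we have $D_1=md$. This proves Theorem 4. ∎

## 5. Proof of Theorem 2

Keep $a=(m+1)d$ and $\beta=a^{2^{N-1}}$. Assume that $Ay=b$ is solvable over $\mathcal O[X]$, where $A$ has $n$ columns. Write $\operatorname{Nm}$ for the norm from $K$ to $\mathbb Q$.

**Lemma 7.** Suppose $Az=\Delta b$, where $0\ne\Delta\in\mathcal O$ and $z\in\mathcal O[X]^n$ has degree $\le D$. Then $Ay=b$ has a solution over $\mathcal O[X]$ of degree at most $\beta\log_2|\operatorname{Nm}\Delta|+D$.

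*Proof.* By Section 2, it suffices to find such a solution over $V[X]$, where $V=\mathcal O_{\mathfrak p}(T)$, for each maximal ideal $\mathfrak p$. Let $\pi$ be a uniformizer, and put $e=v_{\mathfrak p}(\Delta)\le\log_2|\operatorname{Nm}\Delta|$.

Apply Proposition 6(b) to $(A,-b)$ with $J=\{n+1\}$, starting from a syzygy with last entry $1$. This gives a vector $z'$ and a polynomial $f$, both of degree $\le\beta$, with $Az'=(1-\pi f)b$. Then
$$y=\sum_{i=0}^{e-1}(\pi f)^i\,z'+\frac{\pi^e}{\Delta}f^ez\in V[X]^n$$
satisfies $Ay=b$ and has degree $\le e\beta+D$. ∎

It remains to find a small denominator $\Delta$. We do this in two ways.

**The exponent $2^{N+1}$.** Apply the elimination step of Section 3 to $(A,-b)$ a total of $N$ times. Take $V=K$, start with $J=\{n+1\}$, and use $C=\{0,\dots,m_id\}$ at step $i$.

We obtain a constant matrix $A^*$ over $\mathcal O$ with $m_N$ rows. By property 3 of Lemma 5, it has a kernel vector over $K$ whose entries descending from column $n+1$ are $(1,0,\dots,0)$. By Cramer's rule, it has a kernel vector over $\mathcal O$ in which these entries are $(\Delta,0,\dots,0)$, where $\Delta$ is a nonzero minor of $A^*$. The substitutions are invertible over $\mathbb Z$. Undoing the steps therefore gives $Az=\Delta b$ with $z\in\mathcal O[X]^n$ and $\deg z\le\beta$.

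Fix an embedding $\sigma$. Measure a column by the sum of $|\sigma c|$ over all its coefficients $c$. Initially this is at most $m(N+1)^dH_\sigma$. The substitution at step $i$ multiplies it by at most $(1+m_id)^d\le a_i^d$, and the last substitution is trivial. Comparing powers of a variable does not change it.

By (3), $a_0\cdots a_{N-2}\le\beta/a$. Also $m\le a^d$ and $N+1\le\beta$. So every column of $A^*$ has measure at most $\beta^{2d}H_\sigma$, and $|\sigma\Delta|\le(\beta^{2d}H_\sigma)^{m_N}$. Using $\beta\ge4$ and $d\ge2$, we get
$$\log_2|\operatorname{Nm}\Delta|\le[K:\mathbb Q]\,m_N\Bigl(2d\log_2\beta+\frac h{\log2}\Bigr)\le[K:\mathbb Q]\,m_Nd\,(\beta+h).$$
By (3), $(m_N+1)d\le\beta^2$. Lemma 7 now gives a solution of degree at most
$$[K:\mathbb Q]\,\beta^3(\beta+h)\le[K:\mathbb Q]\,a^{2^{N+1}}(h+1).$$

**The exponent $2^{N-1}+10N^2F_N$.** We may assume $N\ge2$. We use Kollár's Nullstellensatz [6]: if polynomials $p_i\in K[X]$ of degree $\le B$, where $B\ge3$, generate the unit ideal, then $1=\sum q_ip_i$ with $\deg q_i\le B^N$.

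Put $B=(6md)^{F_N}\le a^{2F_N}$. By Theorem 4, the syzygies of $(A,-b)$ over $K[X]$ have generators of degree $\le B$. Their last entries generate the unit ideal. So $Ay=b$ has a solution over $K[X]$ of degree at most $D=2B^N$.

The coefficients of such a solution satisfy a linear system with at most $m(D+d+1)^N\le M:=B^{2N^2}$ equations. The nonzero entries of this system are coefficients of $(A,b)$. Cramer's rule gives $Az=\Delta b$ with $z\in\mathcal O[X]^n$, $\deg z\le D$, $\Delta\ne0$ and $|\sigma\Delta|\le(MH_\sigma)^M$. Hence
$$\log_2|\operatorname{Nm}\Delta|\le[K:\mathbb Q]\,M^2(h+1).$$
Lemma 7 gives a solution of degree at most $2[K:\mathbb Q]\beta M^2(h+1)$. Finally, $2M^2\le B^{5N^2}\le a^{10N^2F_N}$. This proves Theorem 2, and with it Theorem 1(a). ∎

## 6. Lower bounds

We build reversible counter machines with nested zero tests, of the kind studied in [12], and encode them by binomials over $\mathbb Z$. Our use of one weighted sum for many zero tests is related to the controlling counters of [4]. The construction was motivated by the growth of lexicographic generic initial ideals [3].

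Assume $N\ge2$ and $d\ge2^{N+2}$. Put
$$\ell=\lceil d/2\rceil,\qquad s=\lfloor d/2^{N-1}\rfloor-2,\qquad E_i=(s\ell)^{2^i}.$$
Then $s\ge d/2^N\ge4$, and
$$d^2/2^{N+1}\le E_0\le d^2.\tag{5}$$
Fix $r$ with $0\le r\le N-2$. Let $e_1,\dots,e_{N-1}$ be the unit vectors of $\mathbb Z^{N-1}$.

### 6.1. One squaring per counter

A *net* is a finite directed graph with labelled edges. A *configuration* is a triple $(q,y,\tau)$, where $q$ is a vertex, $y\in\mathbb N^{N-1}$ and $\tau\in\mathbb Z$. There are three kinds of edge:

* an *update* $v$ adds $v$ to $y$, where $v=ce_j$ for some $j$ and some integer $c$ with $|c|\le\ell$;
* a *test* $\zeta_i$, for $1\le i\le r$, changes nothing but can be traversed only if $y_1=\dots=y_i=0$;
* a *tick* adds $1$ to $\tau$.

Every edge can also be traversed backwards, with the opposite effect. A *run* is a sequence of traversals along which $y$ stays nonnegative.

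For $0\le i\le r$ and $v=\pm e_j$ with $j>i$, we define a net $G_i(v)$ with two terminals, *in* and *out*. The net $G_0(v)$ is a path of $s$ edges, each with update $\ell v$. For $i\ge1$, the net $G_i(v)$ consists of a path and a cycle sharing the vertex $q_2$:
$$\mathit{in}\xrightarrow{\ \zeta_i\ }q_1\xrightarrow{\ G_{i-1}(e_i)\ }q_2\xrightarrow{\ \zeta_i\ }\mathit{out},\qquad\qquad q_2\xrightarrow{\ -e_i\ }q_3\xrightarrow{\ G_{i-1}(v)\ }q_2.$$
An arrow labelled by a net stands for a fresh copy of that net, attached at its terminals. By induction, $G_i(v)$ has $2^i(s+2)-3$ nonterminal vertices.

**Lemma 8.**

(a) A run in $G_i(v)$ from a terminal to a terminal changes $y$ by $\varepsilon E_iv$. Here $\varepsilon=1$ for runs from *in* to *out*, $\varepsilon=-1$ for runs from *out* to *in*, and $\varepsilon=0$ otherwise.

(b) If $y_1=\dots=y_i=0$ and $y+E_iv\ge0$, there is a run from $(\mathit{in},y,\tau)$ to $(\mathit{out},y+E_iv,\tau)$. Along it, $y_j\le E_{j-1}$ for $j\le i$, and each other counter stays between its initial and final values.

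*Proof.* Both claims are clear for $i=0$. Let $i\ge1$.

(a) Cut the run at its visits to the five displayed vertices. Each piece is a single edge or a terminal-to-terminal run in one of the two smaller nets. Counted with sign, the run crosses $G_{i-1}(e_i)$ exactly $\varepsilon$ times. It crosses the two arrows of the cycle the same signed number of times, say $c$. By induction, its total effect is
$$(\varepsilon E_{i-1}-c)\,e_i+cE_{i-1}v.$$
A nonempty run between terminals starts and ends with a test $\zeta_i$, so $y_i=0$ at both ends. Hence $c=\varepsilon E_{i-1}$, and the effect is $\varepsilon E_iv$.

(b) Pass the first test, cross $G_{i-1}(e_i)$, go round the cycle $E_{i-1}$ times, and pass the last test. In the smaller nets, use the runs given by induction. ∎

### 6.2. Encoding by binomials

Consider a net with vertices $0,\dots,m-1$, where $m\le d/2-1$, and with no edge from a vertex to itself. Fix an integer $L\ge1$. Define weights $w_0\ge\dots\ge w_r$ by $w_r=L$ and $w_{i-1}=w_i(1+E_{i-1})$. Then
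$$w_i=L+\sum_{i<j\le r}w_jE_{j-1},\qquad W:=w_0=L\,\frac{E_r-1}{E_0-1}.\tag{6}$$
Put $w(y)=\sum_{j=1}^rw_jy_j$.

Name the $N$ variables $X=(Q,Y_1,\dots,Y_{N-1})$. Let $T$ be an auxiliary variable, which will be set equal to $2$. For $\rho\ge0$ write
$$[q,y,\rho]=T^{(m-1-q)W+\rho}\,Q^q\,Y^y.$$
The *reserve* of a configuration $(q,y,\tau)$ is
$$\rho=W-L+\tau-w(y).$$
If $\rho\ge0$, the *code* of the configuration is $[q,y,\rho]$.

To each edge $q\to q'$ attach a *rule*, as follows. Here $v^+$ and $v^-$ are the positive and negative parts of $v$, so that $v=v^+-v^-$.

| Edge | Rule |
|---|---|
| update $v$ | $[q,v^-,w(v^+)]\sim[q',v^+,w(v^-)]$ |
| test $\zeta_i$ | $[q,0,W-w_i]\sim[q',0,W-w_i]$ |
| tick | $[q,0,0]\sim[q',0,1]$ |

To *rewrite* a monomial is to replace a factor equal to one side of a rule by the other side. The *binomial* of a rule is the difference of its two sides at $T=2$. Let $I\subseteq\mathbb Z[X]$ be the ideal generated by these binomials. Rewriting preserves the value at $T=2$ modulo $I$.

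The binomials have degree at most $m-1+\ell\le d$. Since $w(v^\pm)\le W$, their coefficients have absolute value at most $2^{mW}$.

**Lemma 9.**

(a) Let $(q,y,\tau)$ have $\tau<L$ and reserve $\rho\ge0$. If $[q_0,y_0,\rho_0]$ divides its code, then $q_0=q$, $y_0\le y$ and $\rho_0\le\rho$. Every rewriting of its code gives the code of a configuration reached by one legal traversal.

(b) Every run along which $\tau\ge0$ and $y_j\le E_{j-1}$ for all $j\le r$ is realized by rewriting codes.

*Proof.* (a) Since $\tau<L$, we have $\rho<W$. The exponents of $Q$ give $q_0\le q$. The exponents of $T$ give $(q-q_0)W\le\rho-\rho_0<W$. This proves the first claim.

Each rule changes $q$, $y$ and the reserve exactly as its edge does, and it keeps $y$ and the reserve nonnegative. If a test rule applies, then $\rho\ge W-w_i$. This gives $w(y)\le w_i+\tau-L<w_i$, so $y_1=\dots=y_i=0$.

(b) By (6), $w(y)\le W-L$ along the run, so all reserves are nonnegative. This suffices for updates and ticks. At a test $\zeta_i$, (6) gives $w(y)\le w_i-L$, so $\rho\ge W-w_i$. ∎

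The next lemma shows that setting $T=2$ creates no shortcuts.

**Lemma 10.** Let $D\le\infty$, and let $M_0$ be a monomial of $X$-degree $\le D$. Let $\mathcal C$ be the set of monomials obtained from $M_0$ by rewriting through monomials of $X$-degree $\le D$. Suppose the exponents of $T$ in $\mathcal C$ are bounded.

Let $t(\alpha)$ be the largest $t$ with $T^tX^\alpha\in\mathcal C$, or $-1$ if there is none. Define a $\mathbb Z$-linear map
$$\lambda:\mathbb Z[X]\to\mathbb Q/\mathbb Z,\qquad\lambda(X^\alpha)=2^{-t(\alpha)-1}.$$
Then $\lambda(gf)=0$ for every rule binomial $f$ and every $g\in\mathbb Z[X]$ of degree $\le D-d$.

*Proof.* We may assume that $g$ is a monomial. Then $gf=2^cX^\alpha-2^{c'}X^{\alpha'}$, where both terms have degree $\le D$. If $t(\alpha)<c$ and $t(\alpha')<c'$, then $\lambda$ kills both terms.

Otherwise, say $t(\alpha)\ge c$. Rewriting $T^{t(\alpha)}X^\alpha$ gives $t(\alpha')-c'\ge t(\alpha)-c\ge0$. Rewriting $T^{t(\alpha')}X^{\alpha'}$ in the other direction gives the reverse inequality. So $\lambda$ takes the same value on both terms. ∎

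### 6.3. Proof of Theorem 3(b)

Take $r=N-2$, $L=1$, $E=E_r$ and the net $G_r(e_{N-1})$. It has $m=2^{N-2}(s+2)-1\le d/2-1$ vertices and no ticks. Put
$$M_0=[\mathit{in},0,W-1],\qquad M_1=[\mathit{out},0,W-1].$$
Let $f$ and $f'$ be their values at $T=2$. Consider the row consisting of $f$, $f'$ and the rule binomials. By Lemmas 8(b) and 9(b), $f-Y_{N-1}^Ef'\in I$. So this row has a syzygy with first entry $1$.

Form $\mathcal C$ with $D=\infty$. By Lemma 9(a), it consists of codes of configurations reachable from $(\mathit{in},0,0)$. Its exponents of $T$ are less than $mW$, so Lemma 10 applies. By Lemmas 8(a) and 9(a), the only multiple of $M_0$ in $\mathcal C$ is $M_0$, and the only multiple of $M_1$ is $Y_{N-1}^EM_1$. Therefore
$$\lambda(gf)=g(0)/2\ \text{ for all }g,\qquad \lambda(g'f')=0\ \text{ if }\deg g'<E.$$

It follows that in every syzygy of degree $<E$, the first entry has even constant term. This property passes to $\mathbb Z[X]$-combinations, so these syzygies do not generate. Hence $S_{\mathbb Z}(N,d)\ge E$, and (5) completes the proof. ∎

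### 6.4. Proof of Theorem 1(b)

Take $r=N-3$ and $E=E_r$. Use the net consisting of two cycles through the vertex $0$:
$$0\xrightarrow{\ e_{r+1}\ }1\xrightarrow{\ G_r(e_{r+2})\ }0,\qquad\qquad 0\xrightarrow{\ G_r(-e_{r+1})\ }2\xrightarrow{\ \text{tick}\ }0.$$
It has $m=2^{N-2}(s+2)-3\le d/2-1$ vertices.

Consider a run from $(0,0,0)$ that ends at the vertex $0$. Suppose it goes round the two cycles $c_1$ and $c_2$ times, counted with sign. By Lemma 8(a), it ends with $y_{r+1}=c_1-Ec_2$, $y_{r+2}=Ec_1$ and $\tau=c_2$. Since $y_{r+1}\ge0$,
$$y_{r+2}\ge E^2\tau.\tag{7}$$

The code of $(0,0,0)$ is $M_0=T^{mW-L}$. Go round the first cycle $EL$ times and then round the second cycle $L$ times, using the runs of Lemma 8(b). By Lemma 9(b), this rewrites $M_0$ to $T^{mW}Y_{r+2}^{E^2L}$. Hence
$$2^{mW-L}\in I+(2^{mW}).\tag{8}$$

Now form $\mathcal C$ with $D=E^2L-1$. We claim that every element of $\mathcal C$ is the code of a reachable configuration with $\tau<L$. By Lemma 9(a), a first failure would be a forward tick arriving at the vertex $0$ with $\tau=L$. By (7), its code would have $X$-degree greater than $D$, which is excluded.

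Consequently all exponents of $T$ in $\mathcal C$ are less than $mW$. The map $\lambda$ of Lemma 10 therefore kills $2^{mW}\mathbb Z[X]$. It does not kill $2^{mW-L}$, because $M_0\in\mathcal C$. By Lemma 10, every representation witnessing (8) in terms of $2^{mW}$ and the rule binomials has a cofactor of degree at least $E^2L-d$.

It remains to choose $L$. By (5), $E\le d^{2^{N-2}}\le h$. Take
$$L=\lfloor4h/E\rfloor\ge3h/E.$$
Since $s\ge4$ and $\ell\ge m+1$, we have $E_0-1\ge4m$. By (6), $mW\le LE/4\le h$. So all the polynomials in (8) have degree $\le d$ and height $\le h$. Using (5) once more,
$$\gamma(N,d,h)\ge E^2L-d\ge3Eh-d\ge Eh\ge\bigl(d^2/2^{N+1}\bigr)^{2^{N-3}}h.\qquad∎$$

## References

1. M. Aschenbrenner, *Ideal membership in polynomial rings over the integers*, J. Amer. Math. Soc. 17 (2004), 407–441; arXiv:math/0305172.
2. M. Aschenbrenner, *Bounds and definability in polynomial rings*, Q. J. Math. 56 (2005), 263–300; arXiv:math/0306240.
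3. A. Conca and J. Sidman, *Generic initial ideals of points and curves*, J. Symbolic Comput. 40 (2005), 1023–1038.
4. W. Czerwiński and Ł. Orlikowski, *Reachability in vector addition systems is Ackermann-complete*, Proc. FOCS 2021.
5. G. Hermann, *Die Frage der endlich vielen Schritte in der Theorie der Polynomideale*, Math. Ann. 95 (1926), 736–788.
6. J. Kollár, *Sharp effective Nullstellensatz*, J. Amer. Math. Soc. 1 (1988), 963–975.
7. D. Lazard, *Algèbre linéaire sur $K[X_1,\dots,X_n]$ et élimination*, Bull. Soc. Math. France 105 (1977), 165–190.
8. D. Lazard, *A note on upper bounds for ideal-theoretic problems*, J. Symbolic Comput. 13 (1992), 231–233.
9. R. Lipton, *The reachability problem requires exponential space*, Research Report 62, Yale University, 1976.
10. E. Mayr and A. Meyer, *The complexity of the word problems for commutative semigroups and polynomial ideals*, Adv. Math. 46 (1982), 305–329.
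11. A. Noubissie, *On quantitative aspects of ideal membership certificate and GCD inequality for polynomials evaluated at almost units*, arXiv:2611.11341 (2026).
12. K. Reinhardt, *Reachability in Petri nets with inhibitor arcs*, Electron. Notes Theor. Comput. Sci. 223 (2008), 239–264.
13. A. Seidenberg, *Constructions in algebra*, Trans. Amer. Math. Soc. 197 (1974), 273–313.
14. C. K. Yap, *A new lower bound construction for commutative Thue systems with applications*, J. Symbolic Comput. 12 (1991), 1–27.
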